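\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nt}[1]{\|#1\|_{\mathbb T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\KL}{\mathrm{KL}}

\title{\bf Large Sets of $t$-Designs: Almost All Block Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

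\begin{document}
\maketitle

\begin{abstract}
A \emph{large set} $\LS[N](t,k,v)$ is a partition of the $k$-subsets of a $v$-set into $N$ $t$-designs of equal size. It can exist only if $N$ divides $\binom{v-i}{k-i}$ for $0\le i\le t$. These conditions are sufficient for $t=1$, by Baranyai's theorem, and for fixed $k$ and large $v$, by a theorem of Keevash. We prove that for every fixed $t$ they are sufficient for all but $o(v)$ block sizes $k$, simultaneously for all $N$. Some block sizes must be excluded. More precisely, the conditions suffice whenever $k/v$ is bounded away from $0$ and $1$, $v$ is large, and each design is to have at least $v^{t-1/6}$ blocks. The previous general theorem for such $k$ requires exponentially many blocks per design. The proof shares its use of exact lattice targets with the argument of Aigner-Horev, Hefetz, and Trushkin for the smoothed Koml\'os problem. It rests on a subgaussian rounding procedure that preserves linear equations exactly and can be iterated.
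\end{abstract}

\section{Introduction}

A \emph{$t$-design} on $[v]$ is a family of $k$-subsets, called \emph{blocks}, such that all $t$-subsets of $[v]$ lie in the same number of blocks. A \emph{large set} $\LS[N](t,k,v)$ is a partition of $\binom{[v]}k$ into $N$ such designs, each having $b:=\binom vk/N$ blocks. Counting the blocks of one design that contain a given $i$-set shows that a large set can exist only if
\begin{equation}\label{eq:div}
N \text{ divides } \binom{v-i}{k-i}\quad\text{for every } 0\le i\le t.
\end{equation}
The existence problem for large sets asks when \eqref{eq:div} is sufficient. It goes back to work of Cayley, Kirkman, and Sylvester around 1850.

For $t=1$, Baranyai~\cite{Bar} proved that \eqref{eq:div} is always sufficient. For $t\ge2$, the problem is best understood when the blocks are small. Lu~\cite{Lu} and Teirlinck~\cite{T91} settled it for Steiner triple systems, and Teirlinck~\cite{T87} constructed large sets with $k=t+1$ for every $t$. Keevash~\cite{K2} proved that \eqref{eq:div} suffices whenever $k$ is fixed and $v$ is large.

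When $k$ grows with $v$, recursive constructions cover certain small values of $N$. For example, Ajoodani-Namini~\cite{AN} settled the case $t=N=2$. Kuperberg, Lovett, and Peled~\cite{KLP} used a local limit theorem to obtain a single design, for any $k$, provided that the divisibility conditions hold and $\min\{b,\binom vk-b\}\ge(Cv/t)^{Ct}$. Lovett, Rao, and Vardy~\cite{LRV} extended this method to large sets. Their criterion requires $\binom vk$ to exceed a fixed power of $N$ with exponent larger than one. Thus, for $k$ proportional to $v$, each of their designs has exponentially many blocks, although \eqref{eq:div} always permits some $b\le v^t$.

Related results appear in discrepancy theory. Bansal, Jiang, Meka, Singla, and Sinha~\cite{BJMSS} proved the Koml\'os conjecture under Gaussian noise by a second moment argument in which sign vectors are weighted by a subgaussian distribution. Aigner-Horev, Hefetz, and Trushkin~\cite{AHT} found a discrete form of the argument. It solves $d$ equations with Rademacher coefficients \emph{exactly}, using only $\omega(d\log d)$ signs.

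\subsection{Our contribution}

\begin{theorem}\label{thm:main}
For every $t\ge2$ and $\delta>0$, the following holds for all sufficiently large $v$. If $\delta v\le k\le(1-\delta)v$, the integer $N$ satisfies \eqref{eq:div}, and $\binom vk/N\ge v^{t-1/6}$, then an $\LS[N](t,k,v)$ exists.
\end{theorem}

For most $k$, the size restriction follows from \eqref{eq:div}. The existence problem is therefore settled for almost all block sizes.

\begin{corollary}\label{cor:main}
Fix $t\ge2$ and let $v\to\infty$. All but $o(v)$ values of $k\in[v]$ have the following property: for every $N$, an $\LS[N](t,k,v)$ exists if and only if \eqref{eq:div} holds.
\end{corollary}

\begin{proof}
Write $(v)_t=v(v-1)\cdots(v-t+1)$. By \eqref{eq:div}, the number $b(k)_t/(v)_t$ is an integer. Hence
\[
b\ge (v)_t\Big/\prod_{0\le i,j<t}\gcd(v-i,k-j).
\]
If each of these divisors is at most $M:=v^{1/(7t^2)}$, then $b\ge v^{t-1/6}$. Since $v-i$ has $v^{o(1)}$ divisors, this excludes at most $v^{1+o(1)}/M$ values of $k$. Now apply Theorem~\ref{thm:main} with $\delta$ arbitrarily small.
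\end{proof}

\begin{remark}{\bf Exceptional block sizes.}
Corollary~\ref{cor:main} cannot hold for all $k$, even near $v/2$. Take $t=2$, $v=4u^2$, and $k=2u^2-u$ with $u$ even. The numbers $bk/v$ and $b(k)_2/(v)_2$ are integers for $b=v/2$ and for $b=\binom vk$, and thus for their greatest common divisor. This last value of $b$ satisfies \eqref{eq:div} but violates Fisher's inequality $b\ge v$. Moreover, for $t=2$, $v=4u-1$, $k=2u-1$, and $b=v$, the existence of even one design is equivalent to that of a Hadamard matrix of order $4u$.
\end{remark}

\begin{remark}{\bf The exponent.}
The constant $1/6$ has not been optimised. The corollary needs an exponent smaller than $t$, so each design must be allowed fewer blocks than the $\binom vt$ equations it has to satisfy.
\end{remark}

\subsection{Our approach}

We take one ingredient from~\cite{AHT}: the target is an exact lattice point of the correct parity. In both arguments, a second moment is analysed through the set $\Diff(x,y)$ on which two samples differ, and errors are controlled by a subgaussian distribution. In~\cite{AHT} that distribution is given and the equations are random. Here the equations are fixed, and the second moment \emph{produces} a subgaussian distribution on their exact solutions, again with $O(D\log D)$ variables for $D$ equations (Lemma~\ref{lem:round}). Subgaussianity then preserves the hypothesis of the lemma, which allows us to iterate.

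To make $D$ smaller than $v^t$, we use an elementary abelian $2$-group $H$ whose generators each move few points. We first distribute the $H$-orbits of blocks into classes, which involves only the $H$-invariant equations. We then select a block from each orbit, one generator at a time. The $H$-translates of the resulting sets cover all but a tiny proportion of the blocks. To absorb the remainder, we prescribe the statistics of some of the sets so that they can be regrouped.

Several other ideas are borrowed. Fourier inversion on the dual torus is used as in~\cite{HoR,KLP}, exponential tilting as in~\cite{BH}, and the passage from an integral relation to an absorber as in~\cite{K2,K3}. We also use a discrete form of Glaeser's inequality, and the Gaussian shift from the proof of the dual Sudakov inequality~\cite{LT}. Lemma~\ref{lem:anti} is an integer-valued relative of the structure theorems in~\cite{FI,KK}.

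\section{Preliminaries}

Throughout, $t$ and $\delta$ are fixed and $v$ is large. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $t$ and $\delta$ and may change between occurrences. We write $\|\cdot\|$ for Euclidean norms and $\nt{x}$ for the distance from $x\in\mathbb R$ to $\mathbb Z$.

\subsection{Key tools}

Identify $\Omega:=\binom{[v]}k$ with a subset of $\{0,1\}^v$, and let $X$ be uniform on $\Omega$. Condition \eqref{eq:div} says that $b\,\Ex P(X)\in\mathbb Z$ for every polynomial $P$ of degree at most $t$ with integer coefficients. Both this condition and the design property survive complementation of the blocks, so we assume that $k\le v/2$.

Let $V_i$ be the space of functions on $\Omega$ given by polynomials of degree at most $i$, with inner product $\la P,Q\ra=\Ex P(X)Q(X)$. Put $V=V_t$. Permutations of $[v]$ act isometrically on $V$. For $y\in\Omega$, define $a(y)\in V$ by $\la a(y),P\ra=P(y)$ for all $P\in V$. The \emph{statistic} of $Y\subseteq\Omega$ is $a(Y):=\sum_{y\in Y}a(y)$. Thus $Y$ is a design with $b$ blocks exactly when
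\[
a(Y)=S:=b\cdot\one .
\]
Let $\Lambda$ be the lattice generated by the vectors $a(y)$. Its dual is the lattice $\cZ$ of integer-valued members of $V$.

\begin{theorem}\label{thm:slice}
\begin{enumerate}
\item[(a)] {\rm\cite{HR}} Over every field, the monomials $x_{i_1}\cdots x_{i_s}$ with $s\le t$, $i_1<\dots<i_s$, and $i_l\ge2l$ for all $l$, are linearly independent on $\Omega$. There are $\binom vt$ of them.
\item[(b)] {\rm\cite{F}} For $i\le t$, the orthogonal complement $U_i$ of $V_{i-1}$ in $V_i$ is spanned by the products $\prod_{l=1}^i(x_{u_l}-x_{u'_l})$ over $i$ disjoint pairs $\{u_l,u_l'\}$.
\item[(c)] {\rm(\cite{LY}; see \cite[Section 2]{FI})} Every $P\in V$ satisfies $\Ex P(X)^4\le C\|P\|^4$.
\end{enumerate}
\end{theorem}

The $\binom vt$ multilinear monomials of degree $t$ span $V$, so the monomials in (a) form a basis of $V$. Being independent modulo every prime, they form a $\mathbb Z$-basis of $\cZ$. In particular, \eqref{eq:div} implies that $S\in\Lambda$. Any permutation fixing $1,\dots,2t$ permutes this basis.

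We use two further known results. The \emph{Steinitz lemma}~\cite{GS} states that vectors of norm at most $1$ in $\mathbb R^d$ with sum zero can be ordered so that all partial sums have norm at most $d$. Next, let $\mathcal Q$ be a positive definite quadratic form, and let $\nu$ be a probability measure with density $e^{-U}$ on a convex body, where $U-\mathcal Q/2$ is convex. If $F$ is $\ell$-Lipschitz in the norm $\sqrt{\mathcal Q}$, then (see~\cite{BL})
\begin{equation}\label{eq:herbst}
\Ex_\nu\exp(F-\Ex_\nu F)\le \exp(\ell^2/2).
\end{equation}

A full-rank lattice $\Gamma$ in a Euclidean space $W$ is \emph{$D$-regular} if $\dim W\le D$, every point of $W$ is within distance $\sqrt D$ of $\Gamma$, and all non-zero vectors of $\Gamma$ have norm at least $D^{-2}$. Let $\Gamma^*$ be the dual lattice, and put $\omega(\theta)=\min\{1,\dist(\theta,\Gamma^*)\}$. A sequence $a_1,\dots,a_n\in\Gamma$ is \emph{$\gamma$-spread} if $\|a_i\|\le\sqrt D$ for all $i$, and
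\[
\big|\{i:\nt{\la\theta,a_i\ra}\ge\gamma\,\omega(\theta)\}\big|\ge\gamma n\qquad\text{for every }\theta\in W.
\]
Taking $\theta$ small and rescaling gives $\sum_i|\la\theta,a_i\ra|\ge\gamma^2n\|\theta\|$ for all $\theta$. By convex separation,
\begin{equation}\label{eq:tilt}
\text{every $z\in W$ equals $\textstyle\sum_i\zeta_ia_i$ for some reals $|\zeta_i|\le\|z\|/(\gamma^2n)$.}
\end{equation}

Our main tool is the following lemma. It is proved at the end of Section~\ref{sec:main}.

\begin{lemma}\label{lem:round}
For every $\gamma\in(0,1/2)$ there is $C=C(\gamma)$ with the following property. Let $D\ge C$ and $n\ge CD\log n$. Let $a_1,\dots,a_n$ be $\gamma$-spread in a $D$-regular lattice $\Gamma$, and let $p\in[\gamma,1-\gamma]^n$ satisfy $\sum p_ia_i\in\Gamma$. Then there is a random $x\in\{0,1\}^n$ such that $\sum x_ia_i=\sum p_ia_i$ always holds, and
\[
\Ex\, e^{\la u,x-p\ra}\le Ce^{C\|u\|^2}\qquad\text{for every }u\in\mathbb R^n.
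\]
\end{lemma}

\subsection{Auxiliary estimations}

The five lemmas below are proved in Appendix~\ref{app}. In the first two, $\Gamma\subset W$ is $D$-regular, $D$ is large in terms of $\gamma$, and constants depend only on $\gamma$.

\begin{lemma}\label{lem:net}
There is a set $\mathcal N\subset W$ of size at most $D^{5D}$ with the following property. For each $\theta\in W$ there is $\theta'\in\mathcal N$ such that, for all $a\in\Gamma$ with $\|a\|\le\sqrt D$,
\[
\nt{\la\theta',a\ra}\ge\gamma\,\omega(\theta')\quad\Longrightarrow\quad\nt{\la\theta,a\ra}\ge\gamma\,\omega(\theta)/2 .
\]
\end{lemma}

\begin{lemma}\label{lem:rad}
Let $n\ge CD\log n$, and let $a_1,\dots,a_n$ be $\gamma$-spread with $\frac12\sum a_i\in\Gamma$. Put $R=\frac12\sum\eps_ia_i$, where $\eps$ is uniform on $\{-1,1\}^n$. Then $\Pr[R=0]>0$, and
\begin{enumerate}
\item[(i)] $\Pr[R=z]\ge\big(1-C(\|z\|^2+1)/n\big)\Pr[R=0]$ for every $z\in\Gamma$;
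\item[(ii)] $\Ex[e^{\la u,\eps\ra}\mid R=0]\le6e^{2\|u\|^2}$ for every $u\in\mathbb R^n$.
\end{enumerate}
\end{lemma}

The other three lemmas concern the space $V$.

\begin{lemma}\label{lem:anti}
There is $c_1=c_1(t,\delta)\in(0,1)$ with the following property. Let $\chi$ be a $\pm1$-valued character of a group $G$ of permutations of $[v]$, and let $W=\{P\in V:hP=\chi(h)P\text{ for all }h\in G\}$. Then every $P\in W$ satisfies
\[
\Pr\big[\nt{P(X)}\ge c_1\min\{1,\dist(P,\cZ\cap W)\}\big]\ge c_1 .
\]
\end{lemma}

\begin{lemma}\label{lem:cover}
Let $\Pi$ be an orthogonal projection on $V$ that is a linear combination of permutations of $[v]$. Then every point of $\Pi V$ is within distance $C\sqrt{\dim\Pi V}$ of $\Pi\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:kernel}
Let $y,y'\in\Omega$ have Hamming distance $\ell=|\Diff(y,y')|$, and put $\ell_0=2k(v-k)/v$. Then $\|a(y)\|^2=\binom vt$,
\[
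\|a(y)-a(y')\|^2\le Cv^{t-1}\ell,\quad\text{and}\quad|\la a(y),a(y')\ra|\le Cv^{t-1}\big(|\ell-\ell_0|+\sqrt v\big).
\]
\end{lemma}

\section{Proof of the main result -- Theorem~\ref{thm:main}}\label{sec:main}

We begin by defining a group $H$, a set $\Omega^*$ of typical blocks, and a parameter $D$. If $b>v^{t+1}$, let $H$ be trivial, $\Omega^*=\Omega$, and $D=Cv^t$.

If $b\le v^{t+1}$, put $D=Cv^{t-1/5}$. Let $g$ be the power of two in $[v^{4/5},2v^{4/5})$, and choose $r=\lfloor(v-2t)/g\rfloor$ disjoint $g$-subsets of $[v]\setminus[2t]$. On each of them, let an elementary abelian group of order $g$ act regularly. Let $H$ be the direct product of these $r$ \emph{factors}. Let $\Omega^*$ consist of the blocks $y$ for which
\[
\big||\Diff(y,hy)|-\ell_0g/v\big|\le v^{3/5}
\]
holds for every non-identity element $h$ of every factor. The set $\Omega^*$ is $H$-invariant, and $H$ acts freely on it.

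If the coordinates of $y$ were independent with mean $k/v$, then $|\Diff(y,hy)|/2$ would be binomial with $g/2$ trials and mean $\ell_0g/(2v)$. Conditioning on $|y|=k$ increases probabilities by a factor of at most $v+1$. So Hoeffding's inequality and a union bound give the first of the estimates
\begin{equation}\label{eq:few}
|\Omega\setminus\Omega^*|\le|\Omega|\exp(-v^{2/5}/3),\qquad |H|\le\exp(v^{1/5}\log v).
\end{equation}

In both cases, choose a basis $\tau_1,\dots,\tau_m$ of $H$ with each $\tau_j$ in a single factor, and put $H_j=\la\tau_{j+1},\dots,\tau_m\ra$. Let $A_j$ be the operator on $V$ that averages over $H_j$. Set
\[
\Pi_0=A_0,\qquad \Pi_j=A_j-A_{j-1}=A_j(1-\tau_j)/2\quad(1\le j\le m).
\]
Then $V$ is the orthogonal sum of the spaces $W_j=\Pi_jV$. The space $W_0$ consists of the $H$-invariant functions. For $j\ge1$, the space $W_j$ consists of the $H_j$-invariant functions $P$ with $\tau_jP=-P$.

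\begin{lemma}\label{lem:regular}
If the constant in the definition of $D$ is large enough, then for every $j$ the set $\Pi_j\Lambda$ is a $D$-regular lattice in $W_j$ with dual $\cZ\cap W_j$, and $\|\Pi_ja(y)\|^2\le D$ for all $y\in\Omega^*$.
\end{lemma}

\begin{proof}
Suppose first that $H$ is non-trivial. For $j\ge1$ and any $y\in\Omega$, Lemma~\ref{lem:kernel} gives
\[
\|\Pi_ja(y)\|^2\le\|a(y)-a(\tau_jy)\|^2\le Cv^{t-1}g.
\]
For $y\in\Omega^*$ and uniform $h\in H$, summing over the factors and the fixed points gives
\[
\Ex_h\big||\Diff(y,hy)|-\ell_0\big|\le r(v^{3/5}+1)+g+2t=O(v^{4/5}).
\]
Hence $\|\Pi_0a(y)\|^2=\Ex_h\la a(y),a(hy)\ra=O(v^{t-1/5})$. Since $\dim W_j=\Ex\|\Pi_ja(X)\|^2$, these bounds and \eqref{eq:few} yield $\dim W_j=O(v^{t-1/5})$. Lemma~\ref{lem:cover} then bounds the covering radius.

Let $P$ be a monomial of degree at most $t$. The size of its orbit under any subgroup of $H$ divides $g^t$, so $g^t\Pi_jP\in\cZ$. A non-zero $z\in\Pi_j\Lambda$ therefore has $|\la z,P\ra|\ge g^{-t}$ for some such $P$. As $\|P\|\le1$, we get $\|z\|\ge g^{-t}\ge D^{-2}$. The dual is as stated because $\la P,\Pi_ja(y)\ra=P(y)$ for $P\in W_j$.

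If $H$ is trivial, use $\|a(y)\|^2=\dim V\le v^t$, Lemma~\ref{lem:cover}, and the last paragraph with $g=1$.
\end{proof}

Fix $\mu=Cv^{t/2}$ exceeding both $\|a(y)\|$ and the covering radius of $\Lambda$. In both cases,
\begin{equation}\label{eq:small}
D\log b=o(b)\qquad\text{and}\qquad(m+1)\mu=o(b).
\end{equation}
A \emph{type} is a point $s\in\Lambda$ within distance $20\mu$ of the segment $[S/10,S]$. Its \emph{size} $n=\la s,\one\ra$ is an integer in $[b/11,2b]$, and $\|s-n\one\|\le20\mu$. We deduce Theorem~\ref{thm:main} from the following claim.

\begin{claim}\label{clm:main}
Let $s_1,\dots,s_M$ be types with $\Pi_0\sum s_i=a(\Omega^*)/|H|$. Then there are disjoint sets $Y_1,\dots,Y_M\subseteq\Omega^*$, with $a(Y_i)=s_i$ for all $i$, whose union contains exactly one block from each $H$-orbit in $\Omega^*$.
\end{claim}

The deduction uses a statement about the free abelian group with one generator $[s]$ for each type $s$. A \emph{relation} is a sum of two or three generators whose types add up to $S$.

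\begin{lemma}\label{lem:rel}
Let each of $s_1,\dots,s_M\in\Lambda$ be within distance $3\mu$ of $S/2$ or of $S/3$. If a signed sum $\sum\pm s_i$ lies in $\mathbb ZS$, then the corresponding element $\sum\pm[s_i]$ is a signed sum of at most $CMbv^t$ relations.
\end{lemma}

\medskip\noindent
{\bf Claim~\ref{clm:main} and Lemma~\ref{lem:rel} imply Theorem~\ref{thm:main}:}
If $b>v^{t+1}$, apply the claim to $N$ copies of $S$. Suppose then that $b\le v^{t+1}$. Put $E=\Omega\setminus\Omega^*$ and $L=\lceil|\Omega|\exp(-v^{2/5}/3)\rceil$, so that $L\ge\max\{|E|,\sqrt{|\Omega|},b\}$.

Choose one block from each orbit in $\Omega^*$, uniformly and independently. The statistic of the chosen set has mean $a(\Omega^*)/|H|=(NS-a(E))/|H|$, and its total variance is at most $\mu^2|\Omega|$. Hence some choice $Y^*$ satisfies $\|a(Y^*)-NS/|H|\|\le2\mu L$. Put
\[
n_0=\lfloor N/|H|\rfloor-L\qquad\text{and}\qquad w=a(Y^*)-n_0S\in\Lambda .
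\]
Then $\|w-LS\|\le3\mu L$. Round each of the points $iw/(3L)$, $0\le i\le3L$, to a nearest point of $\Lambda$, and take consecutive differences. This writes $w=w_1+\dots+w_{3L}$, where each $w_i\in\Lambda$ is within $3\mu$ of $S/3$.

For $e\in E$, choose $s_e,s_e'\in\Lambda$ within $2\mu$ of $S/2$ such that $s_e+s'_e+a(e)=S$. Then
\[
\sum_{h\in H}\sum_ihw_i-\sum_{e\in E}(s_e+s_e')=\big(N-|H|n_0-|E|\big)S.
\]
By Lemma~\ref{lem:rel}, there are sums $\mathcal A$ and $\mathcal B$ of relations such that
\begin{equation}\label{eq:absorb}
\sum_{h\in H}\sum_i[hw_i]+\mathcal A=\sum_{e\in E}\big([s_e]+[s'_e]\big)+\mathcal B,
\end{equation}
where $\mathcal A$ consists of $n_1\le C|H|Lv^{2t+1}$ relations. Since $N\ge|\Omega|v^{-t-1}$, the definition of $L$ and \eqref{eq:few} give $n_1\le n_0$.

Consider the list consisting of $w_1,\dots,w_{3L}$, the types occurring in $\mathcal A$ with their multiplicities, and $n_0-n_1$ copies of $S$. Its sum is $a(Y^*)$, so Claim~\ref{clm:main} applies to it. The $H$-translates of the resulting sets partition $\Omega^*$, and $a(hY)=h\,a(Y)$. We group these translates as follows.
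\begin{itemize}
\item Each translate of a set assigned to one of the $n_0-n_1$ copies of $S$ is a design.
\item For each $h\ne1$ and each relation in $\mathcal A$, the $h$-translates of its two or three sets together form a design.
\item The statistics of the remaining sets are listed by the left side of \eqref{eq:absorb}. Regroup these sets according to the right side. Each relation in $\mathcal B$ gives a design, and so does each pair $s_e,s'_e$ together with the block $e$.
\end{itemize}
This partitions $\Omega$ into sets with statistic $S$, as required.\hfill$\square$

\medskip
It remains to prove Claim~\ref{clm:main}, Lemma~\ref{lem:rel}, and Lemma~\ref{lem:round}.

\begin{proof}[Proof of Claim~\ref{clm:main}]
For each $j$, apply Lemma~\ref{lem:net} to $\Pi_j\Lambda$ with parameter $c_1$. Each $P$ in the resulting net defines a \emph{test of level $j$}, namely
\[
\cG=\{y\in\Omega:\nt{P(y)}\ge c_1\omega(P)\}.
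\]
There are $\exp(O(D\log v))$ tests in total, and each has density at least $c_1$ by Lemma~\ref{lem:anti}. Tests of level $0$ are $H$-invariant, and tests of level $j\ge1$ are $H_{j-1}$-invariant.

Put $\gamma=\min\{c_1^2/8,1/100\}$. If every test of level $j$ contains at least $\gamma n$ of the blocks $y_1,\dots,y_n\in\Omega^*$, then the vectors $\Pi_ja(y_i)$ are $\gamma$-spread. By \eqref{eq:small}, the size requirement of Lemma~\ref{lem:round} holds for all $n\ge b/11$.

\medskip\noindent
{\bf Distributing the orbits.}
For an orbit $O\subseteq\Omega^*$, put $a_O=\Pi_0a(y)$, where $y\in O$, and put $\phi_\cG(O)=|O\cap\cG|/|O|$. For $I\subseteq[M]$, put $s_I=\sum_{i\in I}s_i$ and $n_I=\la s_I,\one\ra$. We halve $[M]$ repeatedly. To each index set $I$ that arises, we assign a set $\cO_I$ of orbits such that
\begin{equation}\label{eq:inv}
\sum_{O\in\cO_I}a_O=\Pi_0s_I,\qquad \frac1{n_I}\sum_{O\in\cO_I}\phi_\cG(O)\ge\frac{c_1}2\quad\text{for every test }\cG.
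\end{equation}
The first condition forces $|\cO_I|=n_I$. For $I=[M]$ we take all orbits in $\Omega^*$. The averages are then at least $c_1-o(1)$.

Suppose that \eqref{eq:inv} holds and $|I|\ge2$. The vectors $s_i-(n_{\{i\}}/n_I)s_I$, $i\in I$, have norm $O(\mu)$ and sum zero. Their sum over a random $\lfloor|I|/2\rfloor$-subset of $I$ therefore has mean square norm $O(\mu^2|I|)$. So some subset $I'$ of this size satisfies
\[
\|s_{I'}-ps_I\|\le C\mu\sqrt{|I|},\qquad\text{where } p=n_{I'}/n_I\in[1/66,65/66].
\]
The vectors $a_O$, $O\in\cO_I$, are $\gamma$-spread. By \eqref{eq:tilt}, there are numbers $p_O$ with $|p_O-p|\le C\mu/(b\sqrt{|I|})$ and $\sum p_Oa_O=\Pi_0s_{I'}$. Apply Lemma~\ref{lem:round}. By its subgaussian bound and a union bound, some outcome $x$ satisfies
\[
\Big|\sum_O\phi_\cG(O)(x_O-p_O)\Big|\le C\sqrt{n_ID\log v}\qquad\text{for every test }\cG.
\]
Assign the orbits with $x_O=1$ to $I'$ and the others to $I\setminus I'$. Both parts satisfy the first condition in \eqref{eq:inv}. Each average changes by at most
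\[
C\big(\mu/b+\sqrt{D\log v/b}\,\big)\,|I|^{-1/2}.
\]
Along any branch, $|I|$ decreases geometrically, so these changes total $o(1)$ by \eqref{eq:small}. Thus \eqref{eq:inv} persists until all index sets are singletons.

\medskip\noindent
{\bf Selecting a block from each orbit.}
Fix a type $s$ from the list, of size $n$. Let $y_1,\dots,y_n$ be arbitrary representatives of the orbits assigned to it. In step $j=1,\dots,m$, we replace some of the $y_i$ by $\tau_jy_i$, with the aim that afterwards
\begin{equation}\label{eq:step}
A_j\sum_ia(y_i)=A_js.
\end{equation}
This holds for $j=0$, and for $j=m$ it is the required conclusion. Step $j$ does not alter $A_{j-1}a(y_i)$. Write $x_i=1$ if $y_i$ is kept and $x_i=0$ otherwise, and put $a_i=\Pi_ja(y_i)$, evaluated before the step. Given \eqref{eq:step} for $j-1$, we need $\sum(2x_i-1)a_i=\Pi_js$, that is,
\[
\sum_ix_ia_i=z:=\tfrac12\Big(\Pi_js+\sum_ia_i\Big).
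\]

We first check the parity condition $z\in\Pi_j\Lambda$. Let $Q\in\cZ\cap W_j$. Expand $Q$ in the basis of Theorem~\ref{thm:slice}(a), which is permuted by $H$, and let $Q^+$ be the sum of the terms with positive coefficients. Then $Q^+$ is $H_j$-invariant and $Q=Q^+-\tau_jQ^+$. The function $Q'=Q^++\tau_jQ^+\in\cZ$ is $H_{j-1}$-invariant, and $Q'-Q\in2\cZ$. By \eqref{eq:step} for $j-1$,
\[
2\la z,Q\ra\equiv\la s,Q'\ra+\sum_iQ'(y_i)=2\la s,Q'\ra\equiv0\pmod2 .
\]
So $z$ pairs integrally with the dual lattice, as needed.

Suppose that the $a_i$ are $\gamma$-spread. Since $\|\Pi_js\|\le20\mu$, \eqref{eq:tilt} gives $p$ with $\sum p_ia_i=z$ and $|2p_i-1|\le\zeta:=C\mu/b$. We then draw $x$ according to Lemma~\ref{lem:round}. If the $a_i$ are not $\gamma$-spread, we declare \emph{failure}, and use independent fair bits, with $p_i=1/2$, in this and all later steps. It suffices to show that failure has probability less than one.

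Fix a test $\cG$. Let $\phi_{i,j}$ be the proportion of the $H_j$-orbit of $y_i$ that lies in $\cG$ after step $j$, and put $\Psi_j=\sum_i\phi_{i,j}^2$. By \eqref{eq:inv}, $\Psi_0\ge c_1^2n/4$. We have $\phi_{i,j}=\phi_{i,j-1}+(2x_i-1)\Delta_i$, where $\Delta_i$ is determined before step $j$ and $|\Delta_i|\le1/2$. Consequently,
\[
\Psi_j-\Psi_{j-1}\ge\sum_i4\phi_{i,j-1}\Delta_i(x_i-p_i)+\sum_i\Delta_i^2-\zeta n .
\]
Let $C_0\ge1$ be the constant of Lemma~\ref{lem:round}, and put $\sigma=1/(16C_0)$. Conditionally on the past,
\[
\Ex\, e^{-\sigma(\Psi_j-\Psi_{j-1})}\le C_0\exp\Big((16C_0\sigma^2-\sigma)\sum_i\Delta_i^2+\sigma\zeta n\Big)=C_0e^{\sigma\zeta n}.
\]
As $m=o(n)$ and $m\zeta=o(1)$, Markov's inequality gives $\Pr[\Psi_m<c_1^2n/8]\le e^{-cn}$.

Now $\Psi_m$ is the number of final blocks in $\cG$. By \eqref{eq:small} and a union bound, with positive probability every test contains at least $\gamma n$ final blocks. Membership in a test of level $j$ is unaffected by steps $j,\dots,m$. So on this event the vectors were $\gamma$-spread at every step, and no failure occurred.
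\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rel}]
Write $\xi\approx\xi'$ if $\xi-\xi'$ is a signed sum of $O(1)$ relations. Fix $u\in\Lambda$ within $\mu$ of $S/10$. For $e\in\Lambda$ with $\|e\|\le12\mu$, put $\{e\}=[u+e]-[u]$.

Let $s\in\Lambda$ be within $7\mu$ of the segment $[S/10,S/2]$. Then $s'=S-s-u-e$ is a type, and both $[s+e]+[u]+[s']$ and $[s]+[u+e]+[s']$ are relations. Therefore
\begin{equation}\label{eq:shift}
[s+e]-[s]\approx\{e\}.
\end{equation}
Taking $s=u+e'$ shows that
\begin{equation}\label{eq:add}
\{e\}+\{e'\}\approx\{e+e'\}\qquad\text{whenever }\|e\|,\|e'\|\le6\mu .
\end{equation}
In particular, $-\{e\}\approx\{-e\}$ for such $e$, since $\{0\}=0$.

Now let $s$ be within $3\mu$ of $S/2$ or $S/3$. Rounding points of the segment gives a lattice path from $u$ to $s$ with $O(b)$ steps $e_l$, each of norm at most $4\mu$. By \eqref{eq:shift}, $[s]-[u]$ equals $\sum\{e_l\}$ up to $O(b)$ relations, where $\sum e_l=s-u$.

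Choose such points with $u_1+u_2=S=u_3+u_4+u_5$. Subtracting the two relations gives
\[
[u]\approx\sum_{i=1}^2([u_i]-[u])-\sum_{i=3}^5([u_i]-[u]),
\]
and the corresponding signed sum of the vectors $u_i-u$ is $u$. Hence, up to $O(b)$ relations, $[s]$ itself is a sum of $O(b)$ terms $\{e\}$ whose vectors have norm at most $4\mu$ and sum $s$.

Suppose that $\sum\pm s_i=\ell S$, so that $|\ell|\le M$. Subtract $\ell$ copies of the relation $[u_1]+[u_2]$ from $\sum\pm[s_i]$. Up to $O(Mb)$ relations, the result is $\sum_{i=1}^{M'}\{e_i\}$, where $M'=O(Mb)$, $\|e_i\|\le4\mu$, and $\sum e_i=0$.

Put $d=\dim V$. By the Steinitz lemma, we may assume that the partial sums $z_i=e_1+\dots+e_i$ have norm at most $4\mu d$. For $0\le i\le M'$ and $0\le l\le4d$, let $z_{i,l}$ be a point of $\Lambda$ nearest to $lz_i/(4d)$. Neighbouring points of this grid differ by at most $6\mu$, so \eqref{eq:add} gives
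\[
\{z_{i-1,l}-z_{i-1,l-1}\}+\{z_{i,l}-z_{i-1,l}\}\approx\{z_{i,l-1}-z_{i-1,l-1}\}+\{z_{i,l}-z_{i,l-1}\}.
\]
Sum this over all $4dM'$ cells. Interior edges cancel, three sides of the grid are identically zero, and the fourth side contributes $\sum\{e_i\}$. This sum is therefore a signed sum of $O(Mbv^t)$ relations.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Here all constants depend only on $\gamma$, and the constant in the hypothesis $n\ge CD\log n$ is chosen last. Write $Ax=\sum x_ia_i$ and $z^*=Ap$. Put
\[
\KL(q)=\sum_i\Big(p_i\log\frac{p_i}{q_i}+(1-p_i)\log\frac{1-p_i}{1-q_i}\Big),
\]
and let $\mathcal P$ be the compact set of all $q\in(0,1)^n$ with $Aq=z^*$ and $\KL(q)\le\gamma^3n/4$. Fix $q\in\mathcal P$. Let $x,y$ be independent samples from the product measure on $\{0,1\}^n$ with mean $q$. For $z\in\Gamma$, put
\[
f_q(z)=\Pr[Ax=z]\qquad\text{and}\qquad J(z)=-\log f_q(z)\in[0,\infty].
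\]

\medskip\noindent
{\bf The second moment.}
Put $w=(x+y)/2$ and $T=\Diff(x,y)$. Given $w$, the vector $\eps=x-y$ is uniform on $\{-1,1\}^T$. Moreover, $Ax=Aw+R$ and $Ay=Aw-R$, where $R=\frac12\sum_{i\in T}\eps_ia_i$.

Call $w$ \emph{good} if $|T|\ge\gamma^2n/8$ and $(a_i)_{i\in T}$ is $\gamma^2/8$-spread. By Pinsker's inequality, $|q_i-p_i|\le\gamma/2$ for all but at most $\gamma n/2$ indices. Each index satisfying this bound belongs to $T$ independently with probability at least $\gamma/2$. Fix $\theta'$ in the net of Lemma~\ref{lem:net}. By Chernoff's bound, except with probability $e^{-\gamma^2n/32}$, at least $\gamma^2n/8$ indices $i\in T$ satisfy $\nt{\la\theta',a_i\ra}\ge\gamma\omega(\theta')$. A union bound shows that $w$ is good except with probability $e^{-cn}$, where $c:=\gamma^2/64$.

If $w$ is good and $Aw\in\Gamma$, then $R$ takes values in $\Gamma$ and Lemma~\ref{lem:rad} applies. Thus, for $z,e\in\Gamma$ with $\|e\|\le3\sqrt D$,
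\[
f_q(z+e)f_q(z-e)=\Pr[Aw=z,\,R=e]\ge\big(1-O(D/n)\big)\big(f_q(z)^2-e^{-cn}\big).
\]
Hence, for some positive $\eta=O(D/n)$,
\begin{equation}\label{eq:concave}
J(z+e)+J(z-e)\le2J(z)+2\eta\qquad\text{whenever }J(z)\le cn/4 .
\end{equation}

\medskip\noindent
{\bf Reaching the target.}
We claim that, for $e$ as above,
\begin{equation}\label{eq:glaeser}
\sqrt{J(z+e)}\le\sqrt{J(z)}+\sqrt{2\eta}\qquad\text{whenever }J(z)\le cn/12.
\end{equation}
By \eqref{eq:concave}, $\sigma:=J(z+e)-J(z)$ is finite, and we may assume that it is positive. Put $\ell=\lfloor\sqrt{J(z)/\eta}\rfloor+1$. Applying \eqref{eq:concave} successively at $z,z-e,\dots$ gives
\[
J(z-ie)\le J(z)-i\sigma+\eta i(i+1)\qquad(0\le i\le\ell).
\]
These applications are valid, because for $i<\ell$ the right side is at most $3J(z)\le cn/4$. Since $J(z-\ell e)\ge0$, we obtain $\sigma\le J(z)/\ell+\eta(\ell+1)\le2\sqrt{\eta J(z)}+2\eta$. This implies \eqref{eq:glaeser}.

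As $\Ex\|Ax-z^*\|^2\le nD/4$, the ball of radius $\sqrt{nD}$ about $z^*$ contains $Ax$ with probability at least $3/4$. It contains at most $(1+2D^2\sqrt{nD})^D\le n^{3D}$ lattice points. So one of them, say $z_0$, has $J(z_0)\le4D\log n$.

Divide the segment from $z_0$ to $z^*$ into $\lceil\sqrt n\rceil$ equal pieces, and round the division points to $\Gamma$. The steps of the resulting path have norm at most $3\sqrt D$. By induction using \eqref{eq:glaeser}, the value of $\sqrt J$ along the path never exceeds $\sqrt{4D\log n}+\lceil\sqrt n\rceil\sqrt{2\eta}$, which is at most $\sqrt{cn/12}$. We conclude that
\begin{equation}\label{eq:hit}
f_q(z^*)\ge\exp(-O(D\log n))\qquad\text{uniformly for }q\in\mathcal P .
\end{equation}

\medskip\noindent
{\bf Choosing the weights.}
Let $q$ minimise $F(q)=\KL(q)+\log f_q(z^*)$ over $\mathcal P$. We have $F(p)\le0$, whereas \eqref{eq:hit} gives $F>0$ wherever $\KL=\gamma^3n/4$. So $q$ is a local minimum of $F$ on the affine space $Aq=z^*$. Put $\bar x=\Ex[x\mid Ax=z^*]$. Differentiation gives
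\[
\frac{\partial F}{\partial q_i}=\frac{\bar x_i-p_i}{q_i(1-q_i)}.
\]
Since $A(\bar x-p)=0$, the derivative in the direction $\bar x-p$ vanishes. This forces $\bar x=p$.

We take the law of $x$ conditioned on $Ax=z^*$. Condition both $x$ and $y$ in this way, which amounts to conditioning on $Aw=z^*$ and $R=0$. By \eqref{eq:hit}, $w$ is then good except with probability $e^{-cn/2}$. Jensen's inequality and Lemma~\ref{lem:rad}(ii) give
\[
\Ex\, e^{\la u,x-p\ra}\le\Ex\, e^{\la u,x-y\ra}\le6e^{2\|u\|^2}+e^{-cn/2+\sqrt n\|u\|}\le7e^{\|u\|^2/(2c)}.\qedhere
\]
\end{proof}

\section{Concluding remarks}

We have shown that, for each fixed $t$, Baranyai's theorem extends to $t$-designs for almost all block sizes. The proof gives existence only, and it leaves two ranges open: designs with fewer than $v^{t-1/6}$ blocks, and block sizes that tend to infinity but are $o(v)$. In the second range, a monomial is non-zero on a vanishing proportion of the blocks, so the constant in Lemma~\ref{lem:anti} deteriorates.

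\begin{question}
Given $t\ge2$, is there $\eps>0$ such that, for large $v$ and all $t<k\le v/2$, condition \eqref{eq:div} and the bound $\binom vk/N\ge v^{t-\eps}$ imply that an $\LS[N](t,k,v)$ exists?
\end{question}

\appendix
\section{Proofs of Lemmas~\ref{lem:net}--\ref{lem:kernel}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Open cubes of side $D^{-5/2}$ centred at the points of $\Gamma$ are disjoint. Hence
\begin{equation}\label{eq:vol}
\operatorname{vol}(W/\Gamma^*)=1/\operatorname{vol}(W/\Gamma)\le D^{5D/2}.
\end{equation}
Put $\rho=1/(4\sqrt D)$. For non-zero $\theta\in\Gamma^*$, the point $\theta/(2\|\theta\|^2)$ has distance at least $1/(2\|\theta\|)$ from $\Gamma$. So $\|\theta\|\ge2\rho$. Let $\mathcal N$ represent a maximal $\eta$-separated subset of $W/\Gamma^*$, where $\eta=\gamma/(16D)$. Comparing volumes gives $|\mathcal N|\le(D^3/\eta)^D\le D^{5D}$.

If $\omega(\theta)\ge\rho$, take $\theta'$ within $\eta$ of $\theta$ modulo $\Gamma^*$. The premise then gives $\nt{\la\theta,a\ra}\ge\gamma(\omega(\theta)-\eta)-\eta\sqrt D\ge\gamma\omega(\theta)/2$.

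If $0<\omega(\theta)<\rho$, translate $\theta$ so that $\|\theta\|=\omega(\theta)$, and put $\theta_1=\rho\theta/\|\theta\|$. Then $\omega(\theta_1)=\rho$ and $|\la\theta_1,a\ra|\le1/4$. So the conclusion for $\theta_1$ scales down to that for $\theta$. The case $\omega(\theta)=0$ is trivial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rad}]
Put $\kappa=\gamma^3n$ and $\alpha_i(\theta)=\pi\la\theta,a_i\ra$. Since the sequence is spread,
\[
\mathcal E(\theta):=\sum_i\sin^2\alpha_i(\theta)\ge\kappa\,\omega(\theta)^2,\qquad\mathcal Q(\theta):=\sum_i\alpha_i(\theta)^2\ge\kappa\|\theta\|^2 .
\]
As $R\in\Gamma$, the function
\[
\Phi_u(\theta):=\Ex\, e^{\la u,\eps\ra+2\pi\mathrm i\la\theta,R\ra}=\prod_i\cosh\big(u_i+\mathrm i\alpha_i(\theta)\big)
\]
is $\Gamma^*$-periodic. Let $K=\{\theta:|\alpha_i(\theta)|\le1/100\text{ for all }i\}$. The body $4K$ injects into $W/\Gamma^*$, since a point of $8K\cap\Gamma^*$ is orthogonal to every $a_i$. Put
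\[
r(\theta)=\min\{1,\dist(\theta,K)\},\qquad\bar r(\theta)=\min\{1,\dist(\theta,K+\Gamma^*)\}.
\]

Let $I=\int_{4K}\Phi_0$. Integrating over a cube of side $n^{-2}$ about the origin gives $I\ge n^{-2D}/2$. Let $\nu$ have density $\Phi_0/I$ on $4K$. This measure is even, and it satisfies \eqref{eq:herbst} because $-\log\cos x-x^2/2$ is convex. Each $\alpha_i$ is $\pi\sqrt{D/\kappa}$-Lipschitz in the norm $\sqrt{\mathcal Q}$, so a union bound gives $\nu(K)\ge1-1/n$. Thus $\Ex_\nu r\le1/n$. Since $r$ is $\kappa^{-1/2}$-Lipschitz, we have $\nu[r>1/n+s]\le e^{-\kappa s^2/2}$ for $s>0$. Therefore
\begin{equation}\label{eq:r}
\Ex_\nu e^{\kappa r^2/8}\le3 .
\end{equation}

\medskip\noindent
{\bf One translate of $2K$.}
For real $\alpha$ and $|\beta|\le1/25$, the identity $\cos(\alpha+\beta)=\cos\beta\,(\cos\alpha-\sin\alpha\tan\beta)$ and the bound $1+x\le e^x$ give
\[
\cos^2(\alpha+\beta)\le B:=\cos^2\beta\,\exp\big(-(1-\tan^2\beta)\sin^2\alpha-\sin2\alpha\tan\beta\big).
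\]
Since $B\ge1/4$, every real $x$ satisfies
\begin{equation}\label{eq:cosh}
|\cosh(x+\mathrm i(\alpha+\beta))|^2=\sinh^2x+\cos^2(\alpha+\beta)\le B(1+4\sinh^2x)\le Be^{4x^2}.
\end{equation}

Let $K'$ be a translate of $2K$. Let $\theta_0$ minimise $\mathcal E$ on $K'$, with value $\mathcal E_0$. Write a point of $K'$ as $\theta_0+\xi$, so that $\xi\in4K$. Minimality and the convexity of $K'$ give $\sum_i\sin(2\alpha_i(\theta_0))\,\alpha_i(\xi)\ge0$. Multiplying the bounds \eqref{eq:cosh} over $i$, we obtain
\[
|\Phi_u(\theta_0+\xi)|\le e^{2\|u\|^2}\,\Phi_0(\xi)\,e^{-\mathcal E_0/3-F(\xi)},
\]
where $F(\xi)=\frac12\sum_i\sin(2\alpha_i(\theta_0))\big(\tan\alpha_i(\xi)-\alpha_i(\xi)\big)$.

The function $F$ is odd, and on $4K$ it is $\sqrt{\mathcal E_0}/100$-Lipschitz in the norm $\sqrt{\mathcal Q}$. So $\Ex_\nu e^{-2F}\le e^{\mathcal E_0/5000}$ by \eqref{eq:herbst}. Also $\bar r(\theta_0+\xi)\le\omega(\theta_0)+r(\xi)$, and hence $\kappa\bar r(\theta_0+\xi)^2\le2\mathcal E_0+2\kappa r(\xi)^2$. The Cauchy--Schwarz inequality and \eqref{eq:r} now give
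\begin{equation}\label{eq:cell}
\int_{K'}|\Phi_u|\,e^{\kappa\bar r^2/32}\le2Ie^{2\|u\|^2}.
\end{equation}

\medskip\noindent
{\bf The whole torus.}
Let $G$ be a centred Gaussian vector in $W$ with covariance $(32/\kappa)\mathrm{Id}$. A union bound gives $\Pr[G\in K]\ge1/2$. By the symmetry of $K$, we have $\Pr[G\in\xi+K]\ge\frac12e^{-\kappa\|\xi\|^2/64}$ for every $\xi$. It follows that
\[
\Pr[\theta\in G+2K]\ge\tfrac12\exp\big(-\kappa\dist(\theta,K)^2/64\big).
\]
Average \eqref{eq:cell} over $K'=G+2K$, and represent each point of the torus with $\bar r<1$ by a lift nearest to $K$. This bounds the integral of $|\Phi_u|e^{\kappa\bar r^2/64}$ over $\{\bar r<1\}$ by $4Ie^{2\|u\|^2}$.

Where $\bar r=1$, we have $\omega=1$, and \eqref{eq:cosh} with $\beta=0$ gives $|\Phi_u|\le e^{2\|u\|^2-\kappa/2}$. Using \eqref{eq:vol} and $I\ge n^{-2D}/2$, we conclude that
\begin{equation}\label{eq:torus}
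\int_{W/\Gamma^*}|\Phi_u|\,e^{\kappa\bar r^2/64}\le5Ie^{2\|u\|^2}.
\end{equation}

Outside the image of $4K$, we have $\bar r\ge1/(200\sqrt D)$. By \eqref{eq:torus}, that region contributes at most $I/n$ to $\int|\Phi_0|$. Put $I'=I/\operatorname{vol}(W/\Gamma^*)$. For $z\in\Gamma$, Fourier inversion gives
\[
\big|\Pr[R=z]-I'\,\Ex_\nu\cos(2\pi\la\theta,z\ra)\big|\le I'/n .
\]
In particular, $|\Pr[R=0]-I'|\le I'/n$. Part (i) follows because $\Ex_\nu\la\theta,z\ra^2\le\|z\|^2/\kappa$, by \eqref{eq:herbst}. Part (ii) follows from \eqref{eq:torus}, because $\Ex[e^{\la u,\eps\ra};R=0]$ is the mean of $\Phi_u$ over the torus.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anti}]
Put $\eta(P)=(\Ex\nt{P(X)}^2)^{1/2}$. This function is subadditive and $\cZ$-periodic. By Theorem~\ref{thm:slice}(c) and the Paley--Zygmund inequality, $\Pr[|P(X)|\ge\|P\|/2]\ge8\rho^2$ for some constant $\rho>0$. If $\|P\|\le\rho$, then $\Pr[|P(X)|>1/2]\le4\rho^2$, and so
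\begin{equation}\label{eq:smallnorm}
\Pr\big[\nt{P(X)}\ge\|P\|/2\big]\ge4\rho^2 .
\end{equation}
Consequently, non-zero members of $\cZ$ have norm greater than $\rho$, and
\begin{equation}\label{eq:gap}
\dist(P,\cZ)\le\rho\quad\Longrightarrow\quad\dist(P,\cZ)\le\eta(P)/\rho .
\end{equation}

We prove by induction on the degree $t\ge0$, for all $\delta$, that
\begin{equation}\label{eq:rigid}
\min\{1,\dist(P,\cZ)\}\le C\eta(P)\qquad\text{for all }P\in V.
\end{equation}
Degree zero is trivial. We may assume that $\eta=\eta(P)$ is smaller than a suitable constant.

For a transposition $\tau=(i\,j)$, write $P-\tau P=(x_i-x_j)P'$, where $P'$ has degree at most $t-1$ in the other variables. The event $X_i\ne X_j$ has probability at least $\delta$. Given this event, the other coordinates form a uniform $(k-1)$-subset of $v-2$ points. On this smaller space, $\eta(P')\le2\eta/\sqrt\delta$. By induction, $P'$ is within $C\eta$ of an integer-valued function of degree at most $t-1$ there. Multiplying by $x_i-x_j$ gives $\dist(P-\tau P,\cZ)\le C\eta$.

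For permutations $\pi$ and $\sigma$, we have
\begin{equation}\label{eq:cocycle}
P-\pi\sigma P=(P-\pi P)+\pi(P-\sigma P).
\end{equation}
It follows that $\dist(P-\pi P,\cZ)\le2\eta/\rho$ for every $\pi$. Indeed, appending a transposition to $\pi$ raises this bound to at most $2\eta/\rho+C\eta\le\rho$, and then \eqref{eq:gap} restores it.

Choose $Q_\pi\in\cZ$ within $2\eta/\rho$ of $P-\pi P$. By \eqref{eq:cocycle}, the vector $Q_{\pi\sigma}-Q_\pi-\pi Q_\sigma\in\cZ$ has norm at most $6\eta/\rho\le\rho$, so it vanishes. Averaging over $\sigma$ shows that $\bar Q=\Ex_\sigma Q_\sigma$ satisfies $\bar Q-\pi\bar Q=Q_\pi\in\cZ$. Permutations act transitively on $\Omega$, so $\bar Q$ is constant modulo $1$. Also $\|P-\Ex P(X)-\bar Q\|\le2\eta/\rho$. Thus $P$ is within $2\eta/\rho$ of $Q+\beta\one$ for some $Q\in\cZ$ and $|\beta|\le1/2$. Finally, $|\beta|=\eta(\beta\one)\le\eta+2\eta/\rho$. This proves \eqref{eq:rigid}.

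Now let $P\in W$. Suppose first that some $Q\in\cZ$ is within $\rho/2$ of $P$. Then so is $\chi(h)hQ$ for each $h\in G$, and hence $\chi(h)hQ=Q$. So $Q\in\cZ\cap W$, and we apply \eqref{eq:smallnorm} to $P-Q$. Otherwise, \eqref{eq:rigid} gives $\eta(P)\ge c$. Since $\nt{\cdot}\le1/2$, this implies that $\Pr[\nt{P(X)}\ge c/2]\ge3c^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $F=\prod_{l=1}^i(x_{u_l}-x_{u'_l})$ be as in Theorem~\ref{thm:slice}(b), and put $\beta=\Pr[F(X)\ne0]\ge c$. Fix $k-i$ points outside the $i$ pairs. Let $z_F=\sum_yF(y)a(y)\in\Lambda$, where $y$ ranges over the $2^i$ blocks consisting of these points and one point from each pair.

For $P\in V_i$, the $i$-fold difference $\la z_F,P\ra$ does not depend on the $k-i$ fixed points. Averaging over them gives $\la z_F,P\ra=2^i\beta^{-1}\la F,P\ra$. So $z_F$ is orthogonal to $V_{i-1}$, and its component in $U_i$ is $2^i\beta^{-1}F$, which has bounded norm.

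The projection $\Pi$ preserves each $U_i$. Thus the $U_i$-components of the vectors $\Pi z_F$ have bounded norm and span $\Pi U_i$. Choose a basis among them. Rounding coefficients independently and without bias shows that each point of $\Pi U_i$ is within $C\sqrt{\dim\Pi U_i}$ of an integer combination of this basis. Given a point of $\Pi V$, reduce its components in $U_0,U_1,\dots,U_t$, in this order, by subtracting the corresponding combinations of the vectors $\Pi z_F$. No step changes an earlier component, so the remainder has squared norm at most $C\dim\Pi V$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
By symmetry, $\|a(y)\|^2=\Ex\|a(X)\|^2=\dim V=\binom vt$. The function $a(y)$ has degree at most $t$ and is invariant under the stabiliser of $y$. Averaging its monomials over this stabiliser shows that $\la a(y),a(y')\ra=\psi(\ell)$, for a polynomial $\psi$ of degree at most $t$ that does not depend on $y$.

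We have $|\psi|\le v^t$ at $0,2,\dots,2k$. Lagrange interpolation at $t+1$ of these points, spaced at least $cv$ apart, gives $|\psi'|\le Cv^{t-1}$ on $[0,v]$. The first inequality follows, since $\|a(y)-a(y')\|^2=2(\psi(0)-\psi(\ell))$.

The variable $|\Diff(y,X)|$ has mean $\ell_0$ and variance $O(v)$, and $\Ex\,\psi(|\Diff(y,X)|)=\la a(y),\one\ra=1$. Hence $|\psi(\ell_0)|\le Cv^{t-1}\sqrt v$, which gives the second inequality.
\end{proof}

\end{document}
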